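\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath,mathtools,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\numberwithin{equation}{section}

\newcommand{\iu}{\mathrm{i}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\h}{\mathbb{H}^3}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Failure of Weyl's law for twisted cusp forms]{Failure of Weyl's law for twisted cusp forms on hyperbolic $3$-manifolds}
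\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We establish the Phillips--Sarnak phenomenon for character deformations in dimension three. Every nonuniform lattice in $\PSL_2(\C)$ has a subgroup of finite index for which Weyl's law for Maass cusp forms fails for almost every unitary character that is trivial on the cusps: a positive proportion of the expected cusp forms is missing. No assumptions on multiplicities or on values of $L$-functions are made. The proof passes through strongly non-unitary twists, for which we locate a positive proportion of the spectrum and show that it is not cuspidal.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

On congruence quotients of hyperbolic space, Maass cusp forms are as numerous as the Laplace eigenfunctions on a compact manifold of the same volume. Phillips and Sarnak \cite{PS85,PS94} predicted that this abundance is special to arithmetic, and that it is destroyed by a generic deformation of the lattice or of a twisting character. The evidence for this prediction comes from hyperbolic surfaces. In dimension three the lattice is rigid, but the character can still be deformed.

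In this article we prove that such deformations destroy Weyl's law. Although the statement concerns unitary characters only, the proof takes place among \emph{non-unitary} ones. It thereby carries out, in one instance, the idea of using non-unitary twists to understand classical automorphic forms, which motivates the work of Fedosova, Pohl and Rowlett \cite{FPR} and is discussed in \cite{Pohl}.

\subsection{Main results}
Let $\Gamma$ be a torsion-free nonuniform lattice in $\PSL_2(\C)$, let $M\coloneqq\Gamma\backslash\h$, and let $\Delta$ be the non-negative Laplacian. We denote by $X(\Gamma)$ the compact group of unitary characters of $\Gamma$ that are trivial on all parabolic elements. A \emph{cusp form} for $\chi\in X(\Gamma)$ is a square-integrable eigenfunction $u$ of $\Delta$ with
\[
u(\gamma z)=\chi(\gamma)u(z)\qquad(\gamma\in\Gamma,\ z\in\h)
\]
whose zeroth Fourier coefficient vanishes at each cusp. We let $N_\chi(T)$ be the number of linearly independent cusp forms with eigenvalue at most $T^2$, and we set
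\[
\mc W(T)\coloneqq \frac{\vol(M)}{6\pi^2}\,T^3\,.
\]
\emph{Weyl's law for cusp forms} is the assertion that $N_\chi(T)\sim\mc W(T)$ as $T\to\infty$.

\begin{thm}[Failure of Weyl's law]\label{thm:main}
Every nonuniform lattice in $\PSL_2(\C)$ contains a torsion-free subgroup $\Gamma_1$ of finite index with the following property. For each subgroup $\Gamma\subseteq\Gamma_1$ of finite index, $X(\Gamma)$ has positive dimension, and there exists $c>0$ such that
\begin{equation}\label{eq:fail}
\limsup_{T\to\infty}\frac{N_\chi(T)}{\mc W(T)}\leq 1-c
\end{equation}
for Haar-almost every $\chi\in X(\Gamma)$.
\end{thm}

In particular, the theorem applies to all Bianchi groups. We deduce it from a result on one-parameter families of characters. Roughly speaking, a homomorphism $\omega\colon\Gamma\to\R$ is \emph{concentrated} if it vanishes on parabolic elements and its period per unit length is maximal precisely along finitely many closed geodesics, all with irrational holonomy. We refer to Definition~\ref{def:conc} for the precise notion.

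\begin{thm}[Single family; coarse statement]\label{thm:coarse}
Let $\omega\colon\Gamma\to\R$ be concentrated. Then there exists $c>0$ such that, for every $\chi\in X(\Gamma)$, the character $\chi e^{\iu\theta\omega}$ satisfies \eqref{eq:fail} for all but countably many $\theta\in\R$.
\end{thm}

\begin{prop}[Existence of concentrated homomorphisms]\label{prop:exist}
Every nonuniform lattice in $\PSL_2(\C)$ has a torsion-free subgroup of finite index that admits a concentrated homomorphism with infinite cyclic image.
\end{prop}

The refined statement of Theorem~\ref{thm:coarse} is Theorem~\ref{thm:refined} below. It also has a consequence for untwisted cusp forms.

\begin{cor}[Cyclic covers]\label{cor:covers}
Let $\omega\colon\Gamma\to\R$ be concentrated with image $L\Z$. Let $M_p$ be the cover of $M$ associated to $\omega^{-1}(pL\Z)$, and let $N(M_p,T)$ count its untwisted cusp forms with eigenvalue at most $T^2$. Then there exists $c>0$ such that, for all sufficiently large $T$,
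\[
\limsup_{p\to\infty}\frac{N(M_p,T)}{\vol(M_p)}\leq(1-c)\,\frac{T^3}{6\pi^2}\,.
\]
\end{cor}

We emphasize two limitations. We do not prove that \emph{all} cusp forms disappear. Further, the exceptional set in Theorem~\ref{thm:coarse} might contain all characters of finite order, so that we do not obtain a single manifold on which the untwisted Weyl law fails.

\subsection{Motivation and mathematical context}

\subsubsection{The classical case}
The inequality $\limsup N_\chi(T)/\mc W(T)\le1$ is always valid; see Donnelly \cite{Donnelly}. For congruence subgroups, Weyl's law for cusp forms goes back to Selberg in dimension two, and it was proved by Reznikov \cite{Reznikov} in rank one. We refer to \cite{LV} for higher rank. In general, Weyl's law holds only for the eigenvalues and the poles of the scattering determinant taken together; see, e.g., \cite{Kelmer}. Thus, the question is whether these poles can account for a positive proportion of the spectrum.

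\subsubsection{Previous results, and their relation to Theorem~\ref{thm:main}}
For hyperbolic surfaces, Phillips and Sarnak \cite{PS85} showed that a cusp form dissolves under a deformation if a certain Rankin--Selberg $L$-value does not vanish. Under hypotheses on the multiplicities of eigenvalues, generic failure of Weyl's law or generic disappearance of cusp forms was obtained by Wolpert \cite{Wolpert} and Luo \cite{Luo} for deformations of the lattice, and by Phillips and Sarnak \cite{PS94} for deformations of the character. The last article is the closest predecessor of our results. Higher-order conditions for dissolving are given by Petridis and Risager \cite{PR}. Unconditional results are due to Colin de Verdi\`ere \cite{CdV}, who varies the curvature, and to Hillairet and Judge \cite{HJ}, who treat hyperbolic triangles with a cusp.

All of these results are two-dimensional. We are not aware of an earlier example, conditional or not, of a finite-volume hyperbolic $3$-manifold and a unitary character for which Weyl's law for cusp forms fails.

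\subsubsection{Non-unitary twists}
Laplacians, Eisenstein series and Selberg zeta functions with non-unitary twists are studied in \cite{Mueller,DM,FP,FPR}, among others. The motion of the resonances of a hyperbolic cylinder under a non-unitary character is discussed in \cite[Section~2]{Pohl}, and this example will serve as our model.

We borrow several further ideas. The passage to large imaginary quasimomenta is due to Thomas \cite{Thomas}. The use of subharmonicity to spread a lower bound from one complex parameter to generic real parameters is inspired by Christiansen \cite{Christiansen}. The localization in Section~\ref{sec:resolvent} follows the treatment of potential wells by Agmon and by Helffer and Sj\"ostrand \cite{HS}. Finally, the geodesics attached to a concentrated homomorphism form a stretch lamination in the sense of Gu\'eritaud and Kassel \cite{GK}. Rudd \cite{Rudd} constructed stretch laminations with closed leaves by Dehn surgery.

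\subsection{Survey of proofs and organization of this article}
In Section~\ref{sec:objects} we introduce a holomorphic family of operators $A_w$ with discrete spectrum, corresponding to the twists $\chi e^{w\omega}$ with $w\in\C$. We single out the \emph{visible} eigenvalues, which are those detected by a zeroth Fourier coefficient. For imaginary $w$, each of them accounts, generically, for a missing cusp form. In Section~\ref{sec:reduction} we use the maximum principle to \emph{reduce the investigations to large real $w=t$}.

For such a twist, the geodesics of maximal period act as potential wells. Near the left end of the spectrum, $A_t$ then behaves like the twisted Laplacian of a hyperbolic cylinder, which has $\asymp t^3$ eigenvalues in the relevant region. The required resolvent estimates are established in Section~\ref{sec:resolvent}.

In Section~\ref{sec:constant} we show that a positive proportion of these eigenvalues is visible. The eigenfunctions are exponentially small in the cusps, far below our error terms. We therefore evaluate the zeroth Fourier coefficient on a very \emph{low} horosphere, which passes through the wells. Irrationality of the holonomy ensures that the model eigenvalues are distinct. This fails in dimensions four and higher, and it is the reason why we work in dimension three.

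In Section~\ref{sec:exist} we construct concentrated homomorphisms from quasi-Fuchsian surfaces and complete the proofs.

\section{Essential objects and the refined statement of Theorem~\ref{thm:coarse}}\label{sec:objects}

\subsection{General notation}
We write the points of $\h$ as $z=(x,y)\in\C\times\R_{>0}$ and set $|z|^2\coloneqq|x|^2+y^2$. The hyperbolic distance is denoted by $d$. The Poisson kernel
\[
P(z,\xi)\coloneqq\frac{y}{|x-\xi|^2+y^2}\qquad(\xi\in\C)
\]
satisfies $\Delta P(\cdot,\xi)^s=s(2-s)P(\cdot,\xi)^s$. For $\Rea s>1$, the resolvent $(\Delta-s(2-s))^{-1}$ on $\h$ has the kernel
\[
G_s(z,z')=\frac{e^{-(s-1)d(z,z')}}{4\pi\sinh d(z,z')}\,.
\]
We use $(s)_j\coloneqq s(s+1)\cdots(s+j-1)$.

Each loxodromic element of $\Gamma$ is conjugate to a map
\begin{equation}\label{eq:lox}
(x,y)\mapsto(qx,|q|y)\,,\qquad q=e^{-\ell+\iu\vartheta}\,,\quad\ell>0\,.
\end{equation}
It has \emph{irrational holonomy} if $q/\bar q$ is not a root of unity. The traces of $\Gamma$ generate a number field \cite[Theorem~3.1.2]{MR}, and hence $q$ is algebraic.

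The zeroth Fourier coefficient of a Laplace eigenfunction solves a second order differential equation in the height. For a cusp form it therefore vanishes at \emph{every} height, also if the horosphere does not project to an embedded torus.

\subsection{Concentrated homomorphisms}
For a Lipschitz function $f$ we let $\Lip f(z)$ be the infimum of its Lipschitz constants on neighborhoods of $z$. The function $\Lip f$ is upper semicontinuous.

\begin{defi}\label{def:conc}
A homomorphism $\omega\colon\Gamma\to\R$ is \emph{concentrated} if there exists a Lipschitz function $f\colon\h\to\R$ with $f(\gamma z)=f(z)+\omega(\gamma)$ and the following properties.
\begin{enumerate}[label=$\mathrm{(\roman*)}$]
\item The form $df$ has compact support in $M$.
\item We have $\Lip f\le1$. Equality holds exactly on a non-empty finite disjoint union $\mc G\subset M$ of simple closed geodesics, and $f$ has slope $1$ along their lifts.
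\item Each of these geodesics has irrational holonomy.
\end{enumerate}
\end{defi}

By (i), $\omega$ vanishes on parabolic elements. Until the end of Section~\ref{sec:constant} we fix $\omega$, $f$ and a character $\chi\in X(\Gamma)$.

We let $U_r\subset M$ be the open $r$-neighborhood of $\mc G$. By upper semicontinuity, the supremum of $\Lip f$ outside any $U_r$ is less than $1$. We choose $r_0>0$ such that $U_{4r_0}$ is a disjoint union of embedded tubes, and $\kappa\in(0,\frac12)$ such that
\begin{equation}\label{eq:gap}
\Lip f\le1-2\kappa\quad\text{outside }U_{r_0}\,.
\end{equation}
We set
\[
c_0\coloneqq\kappa r_0\,.
\]

For each lift $\mc A\subset\h$ of a component of $\mc G$ there are \emph{adapted coordinates}, in which $\mc A=\{x=0\}$ and $f(0,y)=-\log y$. The stabilizer of $\mc A$ is generated by an element $\gamma_0$ of the form \eqref{eq:lox}, and $\omega(\gamma_0)=\ell$. We write $\chi(\gamma_0)=e^{\iu\vartheta_0}$ with $|\vartheta_0|\le\pi$, and we let
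\[
b\coloneqq\log P(\cdot,0)
\]
be the Busemann function attached to $\mc A$. It coincides with $f$ on $\mc A$.

\begin{lemma}\label{lem:busemann}
In adapted coordinates we have $b\le f\le-\log y$. Further, $f-b\ge2c_0$ at all points of distance at least $2r_0$ from $\mc A$.
\end{lemma}

\begin{proof}
We have $|f(z)+\log y'|\le d(z,(0,y'))$ for all $y'>0$. Letting $y'\to0$ and $y'\to\infty$ yields the first claim. Along the geodesic ray from $z$ to the boundary point $0$, the function $b$ grows at unit speed, so that $f-b$ does not increase. If $d(z,\mc A)\ge2r_0$, then this ray spends time at least $r_0$ at distance between $r_0$ and $2r_0$ from $\mc A$. By \eqref{eq:gap}, $f-b$ drops there by at least $2\kappa r_0$, and it remains non-negative.
\end{proof}

\subsection{Twisted pseudo-Laplacians}
We use the truncation of Lax--Phillips and Colin de Verdi\`ere \cite{CdV}. We fix disjoint embedded cusp neighborhoods that avoid $U_{4r_0}$ and the support of $df$. Let $\mc H$ be the space of square-integrable $\chi$-automorphic functions whose zeroth Fourier coefficients vanish in these neighborhoods, and let $\mc V\coloneqq\mc H\cap H^1$. The embedding $\mc V\to\mc H$ is compact. For $w\in\C$ we consider on $\mc V$ the form
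\[
\mf a_w(v,v')\coloneqq\int_M(dv+wv\,df)\cdot(d\bar v'-w\bar v'\,df)\,,
\]
where the dot is the complex bilinear extension of the metric. The associated operators $A_w$ on $\mc H$ have compact resolvent and form a holomorphic family of type (B) \cite[Section~VII.4]{Kato}. Outside the cusp neighborhoods, $A_w$ acts as $e^{-wf}\Delta e^{wf}$, and $e^{wf}v$ is automorphic for $\chi e^{w\omega}$.

\begin{lemma}\label{lem:basic}
\begin{enumerate}[label=$\mathrm{(\roman*)}$]
\item Each eigenvalue $\lambda$ of $A_w$ satisfies $\Rea\lambda\ge-(\Rea w)^2$.
\item For $\theta\in\R$, the operator $A_{\iu\theta}$ is self-adjoint and non-negative. Its eigenvalues can be enumerated by real-analytic functions $\lambda_j(\theta)$, and each $\sqrt{\lambda_j}$ is $1$-Lipschitz.
\item Uniformly for bounded $\theta$, we have $\#\{j:\lambda_j(\theta)\le T^2\}\le(1+o(1))\mc W(T)$.
\item If $u$ is a cusp form for $\chi e^{\iu\theta\omega}$, then $e^{-\iu\theta f}u$ is an eigenfunction of $A_{\iu\theta}$ with the same eigenvalue.
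\end{enumerate}
\end{lemma}

\begin{proof}
For $w=t+\iu\theta$ we have
\begin{equation}\label{eq:realpart}
\Rea\mf a_w(v,v)=\|dv+\iu\theta v\,df\|^2-t^2\|v\,df\|^2\,,
\end{equation}
which gives (i). The analytic enumeration in (ii) is Rellich's theorem \cite[Theorem~VII.3.9, Remark~VII.4.22]{Kato}. For a normalized eigenfunction $v$ we have $\lambda_j'=2\Rea\langle dv+\iu\theta v\,df,\iu v\,df\rangle$, and hence $|\lambda_j'|\le2\sqrt{\lambda_j}$.

For $\theta=0$, (iii) is the standard upper bound. It follows from Neumann bracketing along the boundaries of the cusp neighborhoods, Weyl's law for the compact part, and separation of variables for the nonzero Fourier modes in the cusps (compare \cite{CdV,Donnelly}). It extends to bounded $\theta$ by (ii). Finally, (iv) holds because $f$ is constant on each horoball lying over a cusp neighborhood.
\end{proof}

\subsection{The visible spectrum}
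Let $S$ be a horosphere based at a parabolic fixed point $\zeta$ with stabilizer $\Gamma_\zeta$. We define the \emph{constant term functional}
\[
\mf c_w(v)\coloneqq\int_{\Gamma_\zeta\backslash S}e^{wf}v\,dA\,.
\]
By the trace theorem, $\mf c_w$ is a bounded functional on $\mc V$ that is entire in $w$. For $w=\iu\theta$ it annihilates the eigenfunctions from Lemma~\ref{lem:basic}(iv). We set
\[
W(\lambda,w)\coloneqq\mf c_w\circ(A_w-\lambda)^{-1}\,.
\]
This is a meromorphic function of $\lambda$ with values in the dual of $\mc H$.

\begin{lemma}\label{lem:visible}
There are multisets $Y_w$ of eigenvalues of $A_w$, for $w\in\C$, with the following properties. Let $D$ be a disc whose boundary avoids the spectrum of $A_{w_0}$. For $w$ near $w_0$, the multiset $Y_w\cap D$ consists of the roots of a monic polynomial $p(\cdot,w)$ whose coefficients are holomorphic in $w$. It contains the poles of $W(\cdot,w)$ in $D$, counted with their orders, and it coincides with them for $w$ outside a discrete set.
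\end{lemma}

\begin{proof}
Near $w_0$, the Riesz projection of $A_w$ for $D$ is holomorphic and of finite rank. In a holomorphic frame of its range, $A_w$ and $\mf c_w$ are given by a matrix $B(w)$ and a row vector $c(w)$. The poles of $W(\cdot,w)$ in $D$ are those of $c(w)(B(w)-\lambda)^{-1}$. Thus, they are the roots of the monic polynomial $p$ of least degree with $c(w)p(B(w))=0$.

This degree is the rank of the vectors $c(w)B(w)^i$, $i\ge0$, and it is maximal outside a discrete set. Off this set the coefficients of $p$ are holomorphic by Cramer's rule. They are bounded, since the roots lie in $D$, and hence extend holomorphically. The identity $c(w)p(B(w),w)=0$ persists for all $w$ near $w_0$, which shows the inclusion. The local definitions agree for generic $w$, and therefore everywhere by continuity.
\end{proof}

We call $Y_w$ the \emph{visible spectrum}.

\subsection{Refined statement of Theorem~\ref{thm:coarse}}

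\begin{thm}[Single family; refined statement]\label{thm:refined}
Let $\omega$ be concentrated. There exists $c>0$ with the following property. For each $\chi\in X(\Gamma)$ and $\Theta>0$ there exists $T_0$ such that, for each $T\ge T_0$, we have
\[
N_{\chi e^{\iu\theta\omega}}(T)\le(1-c)\,\mc W(T)
\]
for all but finitely many $\theta\in[-\Theta,\Theta]$.
\end{thm}

Its non-unitary counterpart is the following.

\begin{thm}[Large real twists]\label{thm:nonunitary}
Let $\omega$ be concentrated. There exist a horosphere $S$ and constants $c_1,t_1>0$ such that, for all $\chi\in X(\Gamma)$ and $t\ge t_1$, the function $W(\cdot,t)$ has at least $c_1t^3$ distinct poles in the disc $|\lambda|\le2t^2$.
\end{thm}

\section{Reduction to non-unitary twists}\label{sec:reduction}

In this section we deduce Theorem~\ref{thm:refined} from Theorem~\ref{thm:nonunitary}. For $\theta\in\R$ we let $n(\theta,T)$ be the number of points of $Y_{\iu\theta}$ in $[0,T^2]$, counted with multiplicity.

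\begin{lemma}\label{lem:unitary}
For all $\theta,\theta'\in\R$ and $T>0$ we have
\begin{equation}\label{eq:shift}
n(\theta',T+|\theta-\theta'|)\ge n(\theta,T)\,.
\end{equation}
For each $T$, and for all but finitely many $\theta$ in any bounded interval,
\begin{equation}\label{eq:missing}
N_{\chi e^{\iu\theta\omega}}(T)\le\#\{j:\lambda_j(\theta)\le T^2\}-n(\theta,T)\,.
\end{equation}
\end{lemma}

\begin{proof}
The locally defined functions $p(\lambda_j(\theta),\iu\theta)$ are real-analytic. Hence $\lambda_j(\theta)\in Y_{\iu\theta}$ holds either for all $\theta$ or only for a discrete set of $\theta$. Let $J$ index the \emph{distinct} functions $\lambda_j$ of the first kind.

We restrict $(\lambda,\theta)$ to a compact set, which meets only finitely many of the graphs of the $\lambda_j$. The resolvent of a self-adjoint operator has simple poles. Thus, for $\theta$ outside a finite set, $Y_{\iu\theta}$ consists there of the poles of $W(\cdot,\iu\theta)$, each with multiplicity one, and these are the pairwise distinct numbers $\lambda_j(\theta)$ with $j\in J$. By continuity, $Y_{\iu\theta}=\{\lambda_j(\theta)\}_{j\in J}$ as multisets for all $\theta$. Now \eqref{eq:shift} follows from Lemma~\ref{lem:basic}(ii).

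At a pole of $W(\cdot,\iu\theta)$, the functional $\mf c_{\iu\theta}$ does not vanish on the eigenspace. The cusp forms therefore correspond to a proper subspace of it, which yields \eqref{eq:missing}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:refined} assuming Theorem~\ref{thm:nonunitary}]
Let $t\ge t_1$, $N\coloneqq\lceil c_1t^3\rceil$ and $K\coloneqq7^8$. We consider the square
\[
\mc R\coloneqq\{w\in\C: 0\le\Rea w\le2t,\ |\Ima w|\le t\}
\]
with center $t$. For $w\in\mc R$ we set
\[
\Phi(w)\coloneqq\max_{Z}\sum_{\lambda\in Z}\log\frac{Kt^2}{|\lambda+5t^2|}\,,
\]
where $Z$ runs through the sub-multisets of $Y_w$ with at most $N$ elements, including the empty one. By Lemma~\ref{lem:basic}(i) we have $|\lambda+5t^2|\ge t^2$, and hence $0\le\Phi\le N\log K$.

Only the points with $|\lambda+5t^2|\le Kt^2$ matter for the maximum. By Lemma~\ref{lem:visible}, $\Phi$ is therefore continuous, and outside a discrete set it is locally the maximum of finitely many harmonic functions. Thus $\Phi$ is subharmonic.

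Theorem~\ref{thm:nonunitary} gives $\Phi(t)\ge N\log(K/7)$. On the left side of $\mc R$ we have $\Phi\le n_*\log K$, where
\[
n_*\coloneqq\max_{|\theta|\le t}n(\theta,7^4t)\,.
\]
By symmetry, this side has harmonic measure $\frac14$ at the center. It follows that
\[
\tfrac78N\log K=N\log(K/7)\le\tfrac34N\log K+\tfrac14n_*\log K\,,
\]
that is, $n_*\ge N/2$. By \eqref{eq:shift}, we obtain $n(\theta,(7^4+2)t)\ge c_1t^3/2$ for \emph{all} $|\theta|\le t$.

Thus there exists $c_2>0$, independent of $\chi$, such that $n(\theta,T)\ge c_2T^3$ for $|\theta|\le\Theta$ and large $T$. Inserting this and Lemma~\ref{lem:basic}(iii) into \eqref{eq:missing} completes the proof.
\end{proof}

\section{Resolvent estimates for large real twists}\label{sec:resolvent}

In this section and the next one, $t$ is large and positive. We set
\[
\delta\coloneqq c_0/10\,,\qquad\mc B\coloneqq\{s\in\C:|s-t|\le\eps t\}\,,\qquad\lambda=s(2-s)\,,
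\]
where $\eps>0$ is sufficiently small. The letter $C$ denotes constants that are independent of $\eps$, $t$, $s$ and $\chi$. We always choose $\eps$ after these constants, and $t$ last.

To each component of $\mc G$ we associate the points
\begin{equation}\label{eq:sjkm}
s_{jkm}\coloneqq t-j-k+\frac{\iu}{\ell}\bigl(\vartheta_0+(j-k)\vartheta+2\pi m\bigr)\qquad(j,k\ge0,\ m\in\Z)\,.
\end{equation}
They are the solutions of
\begin{equation}\label{eq:quant}
\chi(\gamma_0)\,e^{(t-s)\ell}\,q^j\bar q^{\,k}=1\,.
\end{equation}
Let $\Lambda_t$ be the set of these points for all components of $\mc G$, and let $\eta(s)\coloneqq\min\{1,\dist(s,\Lambda_t)\}$.

\subsection{The cylinder}
We fix a lift $\mc A$ with adapted coordinates. Let $\mc F$ be a compact fundamental domain for $\langle\gamma_0\rangle$ in the closed $3r_0$-neighborhood of $\mc A$.

\begin{lemma}\label{lem:cyl}
Let $s\in\mc B\setminus\Lambda_t$. Suppose that $u\in H^2_{\mathrm{loc}}(\h)$ is supported within distance $3r_0$ of $\mc A$ and satisfies $u(\gamma_0z)=\chi(\gamma_0)e^{t\ell}u(z)$. Then
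\[
\|e^{-tf}u\|_{L^2(\mc F)}\le\frac{e^{\delta t}}{\eta(s)}\,\|e^{-tf}(\Delta-\lambda)u\|_{L^2(\mc F)}\,.
\]
\end{lemma}

\begin{proof}
The function $u$ grows at most exponentially along $\mc A$. For $\Rea s$ sufficiently large, Green's formula therefore gives
\begin{equation}\label{eq:green}
u(z)=\int_{\mc F}K_s(z,z')\,(\Delta-\lambda)u(z')\,dz'\,,\qquad
K_s(z,z')\coloneqq\sum_{n\in\Z}\chi(\gamma_0)^ne^{nt\ell}G_s(z,\gamma_0^nz')\,.
\end{equation}
We will continue $K_s$ holomorphically to $\{\Rea s>1\}\setminus\Lambda_t$, where \eqref{eq:green} then remains valid. It suffices to bound the operator with kernel $e^{-tf(z)}K_s(z,z')e^{tf(z')}$ on $L^2(\mc F)$. We split the sum according to a large integer $n_0$.

The $n$-th term of this kernel has absolute value
\[
e^{t(f(\gamma_0^nz')-f(z))}\,|G_s(z,\gamma_0^nz')|\,.
\]
For $n<-n_0$ the exponent is negative, and these terms have a bounded sum. For $|n|\le n_0$ we use that $f$ is $1$-Lipschitz. With $d=d(z,\gamma_0^nz')$, the term is at most $e^{(\eps t+1)d}/(4\pi\sinh d)$. By Schur's test, these terms contribute an operator of norm at most $Ce^{C\eps t}$, where $C$ depends on $n_0$.

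For $n>n_0$ we introduce, for $a_1,a_2\in\C$,
\[
E\coloneqq\frac{(x-a_1x')(\bar x-a_2\bar x')+y^2+a_1a_2y'^2}{yy'}\,,\qquad
F\coloneqq\frac{E+\sqrt{E^2-4a_1a_2}}2\,,
\]
and
\[
g(a_1,a_2)\coloneqq\frac{F^{1-s}}{2\pi\sqrt{E^2-4a_1a_2}}\,.
\]
At $(a_1,a_2)=(q^n,\bar q^{\,n})$ we have $2\cosh d=e^{n\ell}E$ and $e^d=e^{n\ell}F$. Hence
\[
G_s(z,\gamma_0^nz')=e^{-ns\ell}g(q^n,\bar q^{\,n})\,.
\]
For small $\varrho$, the function $g$ is holomorphic on the polydisc $|a_1|,|a_2|\le\varrho$, uniformly for $z,z'\in\mc F$. On this polydisc we have
\[
\log F=-b(z)-\log y'+O(\varrho)\,.
\]
By Lemma~\ref{lem:busemann}, $b(z)+\log y'+f(z')-f(z)\le0$. For $s\in\mc B$ it follows that
\[
e^{t(f(z')-f(z))}\,|g|\le Ce^{C(\eps+\varrho)t}\,,
\]
with $C$ independent of $\varrho$ and $n_0$. We fix $\varrho$ such that $C\varrho\le\delta/2$, and then $n_0$ such that $|q|^{n_0}\le\varrho/2$.

Let $g=\sum g_{jk}a_1^ja_2^k$ be the Taylor expansion, and let $X_{jk}$ denote the left hand side of \eqref{eq:quant}. The terms of $K_s$ with $n>n_0$ sum to
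\[
\sum_{j,k\ge0}g_{jk}\,\frac{X_{jk}^{n_0+1}}{1-X_{jk}}\,,
\]
which provides the continuation. For $s\in\mc B$ we have
\[
|1-X_{jk}|\ge\eta(s)/C\,,\qquad|X_{jk}|^{n_0+1}\le e^{C\eps t}(\varrho/2)^{j+k}\,.
\]
By Cauchy's estimates, this part of the weighted kernel is at most $Ce^{(C\eps+\delta/2)t}/\eta(s)$. The claim follows for small $\eps$ and large $t$.
\end{proof}

\subsection{Localization in the tubes}

\begin{lemma}\label{lem:agmon}
Let $s\in\mc B$ and $(A_t-\lambda)v=g$. Then
\begin{align}
\|v\|_{H^1(M)}&\le C\bigl(t\,\|v\|_{L^2(U_{r_0})}+\|g\|\bigr)\,,\label{eq:ag1}\\
\|v\|_{H^1(M\setminus U_{2r_0})}&\le C\bigl(te^{-c_0t}\|v\|_{L^2(U_{r_0})}+\|g\|\bigr)\,.\label{eq:ag2}
\end{align}
\end{lemma}

\begin{proof}
Let $\varphi\le0$ be a $\kappa$-Lipschitz function on $M$ that is constant on $U_{r_0}$ and vanishes outside $U_{2r_0}$. We test the equation against $e^{2t\varphi}v\in\mc V$. With $\tilde v\coloneqq e^{t\varphi}v$ we obtain, as in \eqref{eq:realpart},
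\[
\|d\tilde v\|^2+\int_M\bigl(-\Rea\lambda-t^2|d(f-\varphi)|^2\bigr)|\tilde v|^2=\Rea\langle e^{t\varphi}g,\tilde v\rangle\,.
\]
For large $t$ we have $-\Rea\lambda\ge(1-3\eps)t^2$. Further, $|d(f-\varphi)|$ is at most $1$ on $U_{r_0}$, and at most $1-\kappa$ elsewhere by \eqref{eq:gap}. For $\eps\le\kappa/6$ this gives
\[
\|d\tilde v\|^2+\tfrac\kappa2t^2\|\tilde v\|^2\le t^2\|\tilde v\|_{L^2(U_{r_0})}^2+\|g\|\,\|\tilde v\|\,,
\]
and hence $\|\tilde v\|_{H^1}\le C\bigl(t\|\tilde v\|_{L^2(U_{r_0})}+\|g\|\bigr)$. The choice $\varphi=0$ yields \eqref{eq:ag1}. The function of the distance to $\mc G$ that rises linearly from $-c_0$ at $r_0$ to $0$ at $2r_0$ yields \eqref{eq:ag2}.
\end{proof}

We fix a smooth function $\psi$ of the distance to $\mc G$, with values in $[0,1]$, that equals $1$ on $U_{2r_0}$ and is supported in $U_{3r_0}$.

\begin{prop}\label{prop:resolvent}
If $s\in\mc B$ and $\eta(s)\ge e^{-2\delta t}$, then $\lambda$ is in the resolvent set of $A_t$, and
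\[
\|(A_t-\lambda)^{-1}\|_{\mc H\to\mc V}\le e^{4\delta t}\,.
\]
\end{prop}

\begin{proof}
Let $(A_t-\lambda)v=g$. On the lift of each tube, $u\coloneqq e^{tf}v$ solves $(\Delta-\lambda)u=e^{tf}g$, and so it is locally in $H^2$. We have
\[
(\Delta-\lambda)(\psi u)=\psi e^{tf}g+[\Delta,\psi]u\,,\qquad
\|e^{-tf}[\Delta,\psi]u\|\le Ct\,\|v\|_{H^1(M\setminus U_{2r_0})}\,.
\]
We apply Lemma~\ref{lem:cyl} to $\psi u$ in each tube and use \eqref{eq:ag2}. This gives
\[
\|v\|_{L^2(U_{r_0})}\le Cte^{3\delta t}\bigl(\|g\|+te^{-c_0t}\|v\|_{L^2(U_{r_0})}\bigr)\,.
\]
Since $3\delta<c_0$, the last term can be absorbed. Now \eqref{eq:ag1} yields $\|v\|_{H^1}\le e^{4\delta t}\|g\|$. In particular, $A_t-\lambda$ is injective. It is then invertible, because $A_t$ has compact resolvent.
\end{proof}

\section{Zeroth Fourier coefficients of quasimodes}\label{sec:constant}

In this section we prove Theorem~\ref{thm:nonunitary}.

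\subsection{Choice of the horosphere}

\begin{lemma}\label{lem:horo}
There exist a horosphere $S$, based at a parabolic fixed point $\zeta$, and a lift $\mc A$ of a component of $\mc G$, with attached Busemann function $b$, such that
\[
\max_Sb\ge H-\frac{c_0}4\,,\qquad\text{where}\quad H\coloneqq\max_Sf\,.
\]
\end{lemma}

\begin{proof}
We fix $\zeta$. Let $\tau$ be a Busemann function that increases towards $\zeta$, normalized such that $f$ is constant on $\{\tau\ge0\}$. We set $S_r\coloneqq\{\tau=-r\}$. The function $f$ attains its maximum on $S_r$ at some point $z$, since it is $\Gamma_\zeta$-invariant.

Let $b'$ be the Busemann function attached to an arbitrary fixed lift. Its base point differs from $\zeta$, as parabolic and loxodromic elements of $\Gamma$ have no common fixed point. The sum $b'+\tau$ is constant on the geodesic between these two points. Since $f\ge b'$, it follows that $f(z)\ge r-C$.

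We consider the segment of length $r$ that joins $\{\tau=0\}$ to $z$. If its projection avoided $U_{c_0/8}$, then $f$ would increase along it by at most $(1-\kappa')r$, for some $\kappa'>0$ independent of $r$. This is impossible for large $r$. We fix such an $r$ and set $S\coloneqq S_r$. The segment then contains a point $z'$ within distance $c_0/8$ of some lift $\mc A$, and hence $b(z')\ge f(z')-c_0/4$.

We now follow the ray from $z'$ towards the base point of $b$. Along it, $b$ grows at unit speed and $\tau\to-\infty$. The ray meets $S$ after time at least $\tau(z')+r=d(z',z)$. At the meeting point we have
\[
b\ge f(z')-\frac{c_0}4+d(z',z)\ge f(z)-\frac{c_0}4\,.\qedhere
\]
\end{proof}

From now on $S$ and $\mc A$ are as in Lemma~\ref{lem:horo}, and we use coordinates adapted to $\mc A$. The constants $C$ may depend on $S$. The trace theorem gives
\begin{equation}\label{eq:trace}
|\mf c_t(v)|\le Ce^{tH}\|v\|_{H^1}\,.
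\end{equation}

\subsection{Quasimodes}
We choose $\eps'\in(0,\eps]$ so small that $|s_{jkm}-t|\le\eps t/2$ for all integers $0\le j,k,m\le\eps't$ and all large $t$. We call these triples \emph{admissible}. For an admissible triple and $s=s_{jkm}$ we set
\[
u_{jkm}(z)\coloneqq\frac1{(s)_j(s)_k}\,\partial_\xi^j\partial_{\bar\xi}^kP(z,\xi)^s\Big|_{\xi=0}\,.
\]
This is an eigenfunction of $\Delta$ with eigenvalue $\lambda_{jkm}\coloneqq s(2-s)$. From $P(\gamma_0z,q\xi)=e^\ell P(z,\xi)$ and \eqref{eq:quant} we obtain
\[
u_{jkm}(\gamma_0z)=\chi(\gamma_0)e^{t\ell}u_{jkm}(z)\,.
\]
Let $\psi_{\mc A}$ be the lift of $\psi$ to the tube about $\mc A$, extended by zero. We define
\[
v_{jkm}(z)\coloneqq e^{-tf(z)}\sum_{\gamma\in\langle\gamma_0\rangle\backslash\Gamma}\chi(\gamma)^{-1}e^{-t\omega(\gamma)}\,(\psi_{\mc A}u_{jkm})(\gamma z)\,.
\]
This function is $\chi$-automorphic, it is supported in $U_{3r_0}$, and it belongs to the domain of $A_t$.

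\begin{lemma}\label{lem:quasi}
On any fixed set on which $|z|$ is bounded away from $0$ we have
\begin{equation}\label{eq:pointwise}
|u_{jkm}(z)|\le e^{C\eps t}e^{(t-j-k)b(z)}\,.
\end{equation}
Further, $\|(A_t-\lambda_{jkm})v_{jkm}\|\le e^{-c_0t}$.
\end{lemma}

\begin{proof}
We treat $\xi$ and $\bar\xi$ as independent complex variables in the polydisc of radius $\eps$. There we have $P(z,\xi)^s=P(z,0)^se^{O(\eps t)}$. By Cauchy's estimates, \eqref{eq:pointwise} holds up to the factor
\[
\frac{j!\,k!}{|(s)_j(s)_k|\,\eps^{j+k}}\le\frac{(\eps t)^{j+k}}{(\eps t/2)^{j+k}}=2^{j+k}\,,
\]
which is absorbed by $e^{C\eps t}$. On compact sets, interior estimates on balls of radius $1/t$ give the same bound for $|du_{jkm}|$, up to a factor $Ct$.

On the tube, $(A_t-\lambda_{jkm})v_{jkm}=e^{-tf}[\Delta,\psi_{\mc A}]u_{jkm}$. By Lemma~\ref{lem:busemann}, $f-b\ge2c_0$ on the support of this function. Its norm is thus at most $Cte^{(C\eps-2c_0)t}\le e^{-c_0t}$.
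\end{proof}

\subsection{Lower bounds for the constant terms}

\begin{prop}\label{prop:constant}
There exists $c_1>0$ such that, for large $t$, at least $c_1t^3$ admissible triples satisfy
\begin{equation}\label{eq:large}
|\mf c_t(v_{jkm})|\ge e^{t(H-c_0/2)}\,.
\end{equation}
\end{prop}

\begin{proof}
Only finitely many double cosets in $\langle\gamma_0\rangle\backslash\Gamma/\Gamma_\zeta$ contain an element $\gamma$ for which $\gamma S$ meets the support of $\psi_{\mc A}$. Let $\mc D$ be a set of representatives for these double cosets and for the trivial one, with $1\in\mc D$. Unfolding gives
\[
\mf c_t(v_{jkm})=\sum_{\gamma\in\mc D}\chi(\gamma)^{-1}e^{-t\omega(\gamma)}\int_{\gamma S}\psi_{\mc A}u_{jkm}\,dA\,.
\]
The horosphere $\gamma S$ is a Euclidean sphere of some diameter $D_\gamma$, tangent to the boundary at $\zeta_\gamma\coloneqq\gamma\zeta\notin\{0,\infty\}$. An inversion at $\zeta_\gamma$ maps it to the plane $y=1/D_\gamma$. A direct calculation then shows that
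\begin{equation}\label{eq:horoint}
\int_{\gamma S}P(z,\xi)^s\,dA=\frac{\pi}{s-1}\,D_\gamma^s\,|\zeta_\gamma-\xi|^{-2s}\qquad(\Rea s>1)\,,
\end{equation}
and that
\[
\rho_\gamma\coloneqq\max_{\gamma S}P(\cdot,0)=D_\gamma|\zeta_\gamma|^{-2}\,.
\]

We first remove the cutoff. At the points of $\gamma S$ with $\psi_{\mc A}\ne1$, Lemma~\ref{lem:busemann} gives $b\le H+\omega(\gamma)-2c_0$. The function $e^{2b}$ is integrable over $\gamma S$ by \eqref{eq:horoint}. Hence \eqref{eq:pointwise} implies
\[
e^{-t\omega(\gamma)}\int_{\gamma S}(1-\psi_{\mc A})\,|u_{jkm}|\,dA\le Ce^{t(H-2c_0+C\eps)}\,.
\]
Differentiating \eqref{eq:horoint}, we find for $s=s_{jkm}$ that
\[
\int_{\gamma S}u_{jkm}\,dA=\frac\pi{s-1}\,\rho_\gamma^s\,\zeta_\gamma^{-j}\bar\zeta_\gamma^{-k}\,.
\]
We set
\[
h_\gamma\coloneqq\log\rho_\gamma-\omega(\gamma)\,,\qquad
\alpha_\gamma\coloneqq\rho_\gamma^{-1+\iu\vartheta/\ell}\zeta_\gamma^{-1}\,,\qquad
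\beta_\gamma\coloneqq\rho_\gamma^{2\pi\iu/\ell}\,.
\]
With \eqref{eq:sjkm} we obtain
\begin{equation}\label{eq:expsum}
\mf c_t(v_{jkm})=\frac\pi{s-1}\sum_{\gamma\in\mc D}\nu_\gamma\,e^{th_\gamma}\,\alpha_\gamma^j\,\bar\alpha_\gamma^k\,\beta_\gamma^m+O\bigl(e^{t(H-2c_0+C\eps)}\bigr)\,,
\end{equation}
where $\nu_\gamma\coloneqq\chi(\gamma)^{-1}\rho_\gamma^{\iu\vartheta_0/\ell}$ has absolute value $1$.

The pairs $(\alpha_\gamma,\beta_\gamma)$ are distinct for distinct double cosets. Indeed, replacing $\gamma$ by $\gamma_0\gamma$ multiplies $\rho_\gamma$ by $e^\ell$ and $\zeta_\gamma$ by $q$, and it leaves the pair unchanged. If $\beta_\gamma=\beta_{\gamma'}$, then we may thus assume that $\rho_\gamma=\rho_{\gamma'}$. Now $\alpha_\gamma=\alpha_{\gamma'}$ implies $\zeta_\gamma=\zeta_{\gamma'}$, that is, $\gamma'\in\gamma\Gamma_\zeta$.

Let $h_*\coloneqq\max h_\gamma$, and let $\mc D_*$ be the set of the $n$ elements at which this maximum is attained. By Lemma~\ref{lem:horo}, we have $h_*\ge h_1\ge H-c_0/4$. The terms of \eqref{eq:expsum} outside $\mc D_*$ are $O(e^{t(h_*-\kappa''+C\eps)})$ for some fixed $\kappa''>0$.

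By Lagrange interpolation, the matrix $(\alpha_\gamma^j\beta_\gamma^m)$, with columns indexed by $\gamma\in\mc D_*$ and rows by $0\le j,m<n$, is injective. Hence, for each $k$, every $(n\times n)$-block of consecutive pairs $(j,m)$ in the admissible range contains a pair with
\[
\Bigl|\sum_{\gamma\in\mc D_*}\nu_\gamma\,\alpha_\gamma^j\,\bar\alpha_\gamma^k\,\beta_\gamma^m\Bigr|\ge C^{-1}e^{-C\eps t}\,.
\]
For small $\eps$ and large $t$, these triples satisfy \eqref{eq:large}. Their number is at least $\frac12n^{-2}(\eps't)^3$.
\end{proof}

\subsection{Poles}

\begin{proof}[Proof of Theorem~\ref{thm:nonunitary}]
We fix an admissible triple that satisfies \eqref{eq:large}, and we write $s_0$, $\lambda_0$, $v_0$ for $s_{jkm}$, $\lambda_{jkm}$, $v_{jkm}$. Let $g_0\coloneqq(A_t-\lambda_0)v_0$.

The disc $\mc B$ contains $O(t^3)$ points of $\Lambda_t$. We can therefore choose $r\in[e^{-\delta t},2e^{-\delta t}]$ such that $\eta(s)\ge e^{-2\delta t}$ on the circle $|s-s_0|=r$. We claim that $W(s(2-s),t)$ has a pole inside this circle. In the resolvent set we have
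\[
\mf c_t(v_0)=W(\lambda,t)g_0+(\lambda_0-\lambda)W(\lambda,t)v_0\,.
\]
If there were no pole, this would give $\mf c_t(v_0)=W(\lambda_0,t)g_0$. The maximum principle, together with \eqref{eq:trace}, Proposition~\ref{prop:resolvent} and Lemma~\ref{lem:quasi}, would then yield
\[
|\mf c_t(v_0)|\le Ce^{tH}e^{4\delta t}e^{-c_0t}=Ce^{t(H-3c_0/5)}\,.
\]
This contradicts \eqref{eq:large} for large $t$, and the claim follows.

It remains to show that the discs for distinct admissible triples $(j,k,m)$ and $(j',k',m')$ are disjoint. If $j+k\ne j'+k'$, then their centers have distance at least $1$. Otherwise this distance equals
\[
\ell^{-1}\,|2i\vartheta+2\pi(m-m')|\,,\qquad\text{where } i\coloneqq j-j'\in\Z\,.
\]
For $i=0$ it is at least $2\pi/\ell$. For $i\ne0$ it is at least $\ell^{-1}|(q/\bar q)^i-1|$. The number $q/\bar q$ is algebraic and not a root of unity, so that Liouville's inequality gives
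\[
|(q/\bar q)^i-1|\ge e^{-C|i|}\ge e^{-C\eps t}\,.
\]
For small $\eps$ and large $t$, the distance of the centers thus exceeds $4e^{-\delta t}$.

Finally, the map $s\mapsto s(2-s)$ is injective on $\mc B$ and takes values in $|\lambda|\le2t^2$. Proposition~\ref{prop:constant} now provides the required number of poles.
\end{proof}

This also completes the proof of Theorem~\ref{thm:refined}.

\section{Existence of concentrated homomorphisms}\label{sec:exist}

Let $\Gamma_0$ be a nonuniform lattice in $\PSL_2(\C)$. By Selberg's lemma we may suppose that it is torsion-free. We will use two results from the topology of $3$-manifolds.

\begin{enumerate}[label=$\mathrm{(T\arabic*)}$]
\item\label{T1} (Cooper--Futer \cite[Theorem~1.1]{CF}.) Any two planes in $\h$ at positive distance are separated by an embedded preimage of a closed immersed quasi-Fuchsian surface in $\Gamma_0\backslash\h$.
\item\label{T2} (Wise \cite{Wise}, see also \cite{AFW}; Scott \cite{Scott}.) Each finitely generated subgroup $\Gamma'\subseteq\Gamma_0$ is separable. Consequently, each compact subset of $\Gamma'\backslash\h$ embeds into $\Gamma_1\backslash\h$ for some subgroup $\Gamma_1\supseteq\Gamma'$ of finite index in $\Gamma_0$.
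\end{enumerate}

\subsection{A geodesic and a wall}

\begin{lemma}\label{lem:irrational}
The group $\Gamma_0$ contains a loxodromic element with irrational holonomy.
\end{lemma}

\begin{proof}
The numbers $q/\bar q$ have bounded degree over $\Q$, since the traces lie in a number field. Those that are roots of unity therefore have order dividing a fixed integer $p$. If the claim were false, then $\tr^2(\gamma^p)$ would be real for all $\gamma\in\Gamma_0$. This condition defines a proper real algebraic subset of $\PSL_2(\C)$, which contradicts the Borel density theorem.
\end{proof}

We choose coordinates in which such an element $\gamma_0$ has the form \eqref{eq:lox}. By \ref{T1}, applied to two planes orthogonal to its axis, $\Gamma_0$ contains a convex cocompact surface subgroup $\Sigma$ whose limit set is a Jordan curve that separates $0$ from $\infty$. We denote the complementary domains by $\Omega_+\ni0$ and $\Omega_-\ni\infty$. After passing to a subgroup of index at most two, $\Sigma$ preserves both of them.

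For $L\in\ell\,\Z_{>0}$ we consider the half-spaces
\[
D_+\coloneqq\{|z|\le e^{-L/2}\}\,,\qquad D_-\coloneqq\{|z|\ge e^{L/2}\}\,.
\]
Their distance equals $L$, and it is attained only along a segment $I$ of the axis. The element $\gamma_1\coloneqq\gamma_0^{L/\ell}$ maps $\partial D_-$ onto $\partial D_+$.

\begin{lemma}\label{lem:wall}
We may replace $\Sigma$ by a subgroup of finite index and choose $L$ such that the following holds. The boundary disc of $D_\pm$ lies in $\Omega_\pm$, the half-spaces $\sigma D_\pm$ with $\sigma\in\Sigma$ are pairwise disjoint, and
\[
d(\sigma D_+,D_-)\ge L+1\qquad\text{for all $\sigma\in\Sigma\setminus\{1\}$}\,.
\]
\end{lemma}

\begin{proof}
The first two properties hold for all large $L$, because $\Sigma$ acts freely and properly discontinuously on $\Omega_+\cup\Omega_-$.

The domain $\Omega_+$ is contained in a disc $|\xi|\le R_0$. We fix a closed disc $B\subset\Omega_+$, centered at $0$ and of radius $r$, whose translates are pairwise disjoint. Only finitely many of these translates have radius larger than $r/8$. Since $\Sigma$ is residually finite, we may suppose that $\sigma B$ has radius at most $r/8$ for all $\sigma\ne1$. Then $|\sigma'|\le\frac14$ on $|\xi|\le r/2$ by Cauchy's estimate.

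Let $R\coloneqq e^{L/2}$ be large. For $\sigma\ne1$, the boundary disc of $\sigma D_+$ has radius $\rho\le1/(4R)$ and a center $\xi_0$ with $|\xi_0|\le R_0$. Hence
\[
\cosh d(\sigma D_+,D_-)=\frac{R^2+\rho^2-|\xi_0|^2}{2R\rho}\ge2(R^2-R_0^2)\ge\cosh(L+1)\,.\qedhere
\]
\end{proof}

\subsection{The Lipschitz function}

\begin{proof}[Proof of Proposition~\ref{prop:exist}]
Let $\mc C$ be the convex hull of the limit set of $\Sigma$. The quotient $\Sigma\backslash\mc C$ is compact. The complement of $\mc C$ has two components $E_\pm$, which face $\Omega_\pm$, and we have $D_\pm\subset E_\pm$. We consider the closed $\Sigma$-invariant sets
\[
Z_\pm\coloneqq\Sigma D_\pm\cup\{z\in E_\pm:d(z,\mc C)\ge L+1\}\,,
\]
and we set
\[
d_\pm\coloneqq d(\cdot,Z_\pm)\,,\qquad f_0\coloneqq\frac{L\,d_-}{d_++d_-}\,.
\]
Every path from $E_+$ to $E_-$ meets $\mc C$. By Lemma~\ref{lem:wall}, we therefore have $d_++d_-\ge L$, with equality exactly on $\Sigma I$. The quotient rule gives
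\[
\Lip f_0\le\frac L{d_++d_-}\,.
\]
Thus $\Lip f_0<1$ outside $\Sigma I$, and $f_0$ has slope $1$ along $I$. Further, $f_0=0$ on $Z_-$ and $f_0=L$ on $Z_+$.

The segment $I$ meets no translate $\sigma I$ or $\sigma D_\pm$ with $\sigma\ne1$. Otherwise there would be a path of length at most $L$ between two half-spaces whose distance is at least $L+1$.

We now remove the interiors of all $\sigma D_\pm$ from $\h$ and divide by $\Sigma$. The result is a complete hyperbolic manifold with two totally geodesic boundary components at positive distance, which are copies of $\partial D_\pm$. Gluing them by $\gamma_1$ produces the complete manifold $\Gamma'\backslash\h$, where $\Gamma'\coloneqq\langle\Sigma,\gamma_1\rangle\subset\Gamma_0$. This is the Klein--Maskit combination \cite[Chapter~VII]{Maskit}.

The segment $I$ closes up to a simple closed geodesic, whose holonomy is that of $\gamma_1$ and hence irrational. The function $f_0$ descends to a Lipschitz map
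\[
\Gamma'\backslash\h\to\R/L\Z\,.
\]
Its local Lipschitz constant equals $1$ on this geodesic and is smaller elsewhere. The map vanishes outside the image of the closed $(L+1)$-neighborhood of $\mc C$, and so it has compact support.

By \ref{T2}, a compact neighborhood of this support embeds into $\Gamma_1\backslash\h$ for some subgroup $\Gamma_1$ of finite index in $\Gamma_0$. We extend the map by zero to $\Gamma_1\backslash\h$ and lift it to a function $f\colon\h\to\R$. Then $f(\gamma z)=f(z)+\omega(\gamma)$ for a homomorphism $\omega\colon\Gamma_1\to L\Z$ with $\omega(\gamma_1)=L$, and $f$ has all properties required in Definition~\ref{def:conc}.
\end{proof}

\subsection{Endgame}

\begin{proof}[Proof of Theorem~\ref{thm:coarse}]
We apply Theorem~\ref{thm:refined} with integer values of $\Theta$ and $T$. The union of the finite exceptional sets is countable. Since the counting function is monotone and $\mc W(T+1)\sim\mc W(T)$, every $\theta$ outside this union satisfies \eqref{eq:fail}.
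\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\Gamma_1$ and $\omega$ be given by Proposition~\ref{prop:exist}, and let $\Gamma\subseteq\Gamma_1$ have finite index. The restriction of $\omega$ to $\Gamma$ is concentrated, with the same function $f$. Thus $X(\Gamma)$ contains the nontrivial one-parameter group $e^{\iu\theta\omega}$, and it has positive dimension.

Let $\mc E\subset X(\Gamma)$ be the set of characters that violate \eqref{eq:fail}, with $c$ as in Theorem~\ref{thm:coarse}. The compactness of $\mc V\to\mc H$ shows that $N_\chi(T)$ is upper semicontinuous in $\chi$, and hence $\mc E$ is a Borel set. For each $\chi$, the set of $\theta$ with $\chi e^{\iu\theta\omega}\in\mc E$ is countable. By Fubini's theorem and the invariance of the Haar measure, $\mc E$ is a null set.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:covers}]
We decompose the cusp forms on $M_p$ under the group of deck transformations. This gives
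\[
N(M_p,T)=\sum_{k=0}^{p-1}N_{e^{\iu\theta_k\omega}}(T)\,,\qquad\theta_k\coloneqq\frac{2\pi k}{pL}\,.
\]
We apply Theorem~\ref{thm:refined} with $\chi=1$ and $\Theta=2\pi/L$, and we fix $T\ge T_0$. Apart from a number of terms that is bounded independently of $p$, each summand is at most $(1-c)\mc W(T)$. The remaining summands are bounded independently of $p$ by Lemma~\ref{lem:basic}. Dividing by $\vol(M_p)=p\vol(M)$ completes the proof.
\end{proof}

\end{document}
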